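\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcounter{num}[section]
\renewcommand{\thenum}{\arabic{section}.\arabic{num}}
\newcommand{\St}[1]{\medskip\noindent\refstepcounter{num}{\bf #1 \thenum\ }}
\newcommand{\Sec}[1]{\bigskip\refstepcounter{section}{\bf \arabic{section}. #1}\medskip}
\newcommand{\Proof}{\noindent{\bf Proof. }}
\def\eps{\varepsilon}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\En{\mathcal{E}}

\title{On corners in nilpotent groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\refstepcounter{section}

In 1974 M. Ajtai and E. Szemer\'edi \cite{AS} found a two--dimensional form of Roth's theorem.

\St{Theorem} {\it Fix $\delta>0$. If $N$ is large enough, then among any $\delta N^2$ points of $\{1,\dots,N\}^2$ there are three of the form $(x,y)$, $(x+n,y)$, $(x,y+n)$ with $n>0$.}

\medskip
This configuration makes sense in every group $\Gamma$ with two generators $a,b$. By a {\it corner} we mean a triple
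\[
  x,\quad a^nx,\quad b^nx \qquad (x\in\Gamma,\ n\ne 0),
\]
and $n$ is its {\it side}. Let $\Gamma(N)$ be the set of elements of word length at most $N$, and put
\[
 r_\Gamma(N)=\frac{1}{|\Gamma(N)|}\max\{|A| : A\subseteq\Gamma(N)\mbox{ has no corner of positive side}\}.
\]
Theorem 1.1 says that $r_{\Z^2}(N)\to0$. H. Furstenberg and Y. Katznelson \cite{FK} obtained this from their recurrence theorem for commuting transformations. I.D. Shkredov proved that $r_{\Z^2}(N)\ll(\log\log\log N)^{-\gamma}$ in \cite{Sh1} and that $r_{\Z^2}(N)\ll(\log\log N)^{-\gamma}$ in \cite{Sh2}, with some $\gamma>0$. In 2025 M. Jaber, Y.P. Liu, S. Lovett, A. Ostuni and M. Sawhney \cite{JLLOS} reached the bound $\exp(-(\log N)^{\gamma})$. Corners in $\Z^2$ with a polynomial side are treated in \cite{KKL}.

In 1998 A. Leibman \cite{Le} replaced commutativity by nilpotency. We state the linear case of his theorem.

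\St{Theorem} {\it Suppose that invertible measure preserving transformations $T_1,\dots,T_k$ of a probability space $(X,\mu)$ generate a nilpotent group. If $\mu(E)>0$, then $\mu(E\cap T_1^{-n}E\cap\dots\cap T_k^{-n}E)>0$ for some $n>0$.}\label{leib}

\medskip
Consequently $r_\Gamma(N)\to0$ for all nilpotent $\Gamma$. The case $k=2$, together with the convergence of the corresponding averages, is the nilpotent Roth theorem of V. Bergelson and A. Leibman \cite{BL1}. They showed in \cite{BL2} that it fails for solvable groups of exponential growth.

These proofs are ergodic and do not tell how fast $r_\Gamma(N)$ decreases. As far as we know, no explicit estimate was available even for the Heisenberg group. There no nonzero powers of $a$ and $b$ commute, so one cannot pass to a commutative subgroup. We solve this problem for all nilpotent groups.

\St{Theorem} {\it For every $c$ there is $C=C(c)$ with the following property. Let $\Gamma=\langle a,b\rangle$ be nilpotent of class at most $c$, let $0<\delta\le1/2$ and $N\ge\exp\exp(\delta^{-C})$. Then every set $A\subseteq\Gamma(N)$ with $|A|\ge\delta|\Gamma(N)|$ contains a corner of positive side.}\label{main}

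\medskip
That is, $r_\Gamma(N)\ll(\log\log N)^{-1/C}$, uniformly in $\Gamma$. For example, in the Heisenberg group this means that a subset of $[1,N]\times[1,N]\times[1,N^2]$ with no triple
\[
 (x,y,z),\quad (x+n,y,z+ny),\quad (x,y+n,z),\qquad n>0,
\]
has $O(N^4(\log\log N)^{-\gamma})$ elements. We also bound the return time in Theorem \ref{leib} for $k=2$.

\St{Theorem} {\it Let invertible measure preserving transformations $T,S$ of a probability space $(X,\mu)$ generate a nilpotent group of class at most $c$. Let $\mu(E)\ge\delta$, where $0<\delta\le1/2$, and put $N=\exp\exp(\delta^{-C})$ with a suitable $C=C(c)$. Then there is $1\le n\le N$ such that}\label{dyn}
\[
 \mu(E\cap T^{-n}E\cap S^{-n}E)\ge 1/N .
\]

Our method does not cover $k\ge3$, and for $\Z^2$ the bound of \cite{JLLOS} is stronger.

The proof uses two techniques of \cite{Sh1,Sh2}: a shortage of corners is turned into a large box norm, and the sets of lines which arise are made uniform before corners are counted. Counting corners through conditional expectations follows \cite{Ch,Ma,Be}. Apart from standard facts on nilpotent groups, we quote one theorem of W. Schmidt \cite{Sc} and two theorems of J. Leng, A. Sah and M. Sawhney \cite{LSS1,LSS2}.

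\Sec{Plan of the proof.}

We work in a box $B_L$ of the free nilpotent group. The two points $a^nx$, $b^nx$ of a corner have the same sum of exponents, which we call the level. We colour the lines $\{a^nx\}_{n\in\Z}$ and the lines $\{b^nx\}_{n\in\Z}$ with $M$ colours. The {\it energy} of a set $A$ measures how well $A$ is predicted by the level and the colour of a line. One round of the argument goes as follows.
\[
\begin{array}{c}
\boxed{\mbox{$A\subseteq B_L$ has no corners; the lines have $M$ colours}}\\
\downarrow\\
\boxed{\begin{array}{c}\mbox{split the levels into progressions on which the joint}\\ \mbox{distribution of the two colours is almost constant}\end{array}}\\
\downarrow\\
\boxed{\mbox{the colours predict many corners inside these progressions}}\\
\downarrow\\
\boxed{\mbox{the energy grows on a box $B_Q$, with $3M$ colours}}
\end{array}
\]
There are $\delta^{-O(1)}$ rounds, and each divides $\log L$ by at most $\exp(\delta^{-O(1)})$. This gives two exponentials.

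Noncommutativity causes two difficulties. The first is that a typical line of one family does not meet a typical line of the other, so the graph of intersections is sparse. In Section 3 we show that walks of bounded length in this graph are nevertheless well spread. The second is that the distribution of colours is not governed by linear phases in the level. We deal with this in Section 4. The energy increment is proved in Section 5.

From now on $c\ge2$ is fixed. The constants $C_1,C_2,\dots$ and the constants in $O(\cdot)$, $\ll$, $\asymp$ depend only on $c$. We write $I_L=\{0,1,\dots,L-1\}$, and $\E$ denotes an average.

\Sec{On free nilpotent groups.}

Let $G$ be the free nilpotent group of class $c$ on $a,b$, and let $G=G_1\supset G_2\supset\dots$ be its lower central series. Each $G_j/G_{j+1}$ is free abelian of some rank $r_j$. The {\it level} is the homomorphism $s:G\to\Z$ with $s(a)=s(b)=1$. Let $H$ be its kernel, and put
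\[
 g(n)=b^{-n}a^n\in H,\qquad R=1+\sum_{j=2}^c jr_j .
\]
Let $v_1=b^{-1}a$, and let $v_2,\dots,v_d$ run through lifts of bases of $G_2/G_3,\dots,G_c$ in this order. Every $x\in G$ is uniquely of the form
\[
 x=a^{s(x)}v_1^{x_1}\cdots v_d^{x_d},\qquad x_i\in\Z .
\]
Give the coordinate $x_i$ the weight $d_i=j$ if $v_i\in G_j\setminus G_{j+1}$, give $s(x)$ the weight $1$, and set $|x|=\max\{|s(x)|,|x_1|^{1/d_1},\dots,|x_d|^{1/d_d}\}$.

We use two classical facts \cite{Ha,Ba,Gu}. First, a coordinate of weight $j$ of $xy$ or of $x^{-1}$ is a polynomial of weighted degree at most $j$ in the coordinates of $x$ and $y$. Second, $|x|$ is comparable to the word length of $x$. In particular,
\[
 |xy|\ll|x|+|y|,\qquad |x^{-1}|\ll|x|,\qquad |\varphi_q(x)|\ll q|x|,
\]
where $\varphi_q$, $q\ge1$, is the endomorphism of $G$ taking $a,b$ to $a^q,b^q$. Define
\[
 \Omega_L=\{h\in H:|h|\le L\},\qquad B_L=\{a^th : t\in I_L,\ h\in\Omega_L\}.
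\]
Then $|\Omega_L|\asymp L^R$.

\St{Lemma} {\it Let $y\in H$, $x\in G$ and $|x|\le L$. Then}\label{fol}
\[
 |x^{-1}yx\,\Omega_L\,\triangle\,\Omega_L|\ll |y|\,|\Omega_L|/L .
\]

\Proof We may suppose that $1\le|y|\le L$. Let $h\in\Omega_L$ and fix a coordinate of weight $j$. The difference of its values at $x^{-1}yxh$ and at $h$ is a polynomial of weighted degree at most $j$ in the coordinates of $x,y,h$. It vanishes when $y=1$, so each of its monomials contains a coordinate of $y$. Hence the difference is $O(|y|L^{j-1})$. On $\Omega_L$ the coordinate is uniformly distributed in $[-L^j,L^j]$. Thus only a proportion $O(|y|/L)$ of the points leaves $\Omega_L$. The two sets have equal size, and the lemma follows.

\medskip
Suppose that $t,t'\in I_L$ and that $y\in G$ has level $t'-t$. Applying the lemma to $a^{t-t'}y\in H$ and $x=a^t$, we get
\begin{equation}\label{slice}
 |y\,a^t\Omega_L\,\triangle\,a^{t'}\Omega_L|\ll|y|\,|\Omega_L|/L .
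\end{equation}

The {\it rank} of a rational form of degree at least $2$ is the least number of products of two rational forms of positive degree whose sum is this form. The next statement is contained in the asymptotic formula of \cite{Sc}.

\St{Theorem} {\it For all $c$ and $r$ there is an integer $h_0$ such that the following holds. Let $F_1,\dots,F_r$ be rational forms in $n$ variables, of degrees between $2$ and $c$. Suppose that every nontrivial rational linear combination of forms $F_i$ of one degree has rank at least $h_0$. Then the number of their common integer zeros in $[-L,L]^n$ is at most a constant, depending on the forms, times $L^{\,n-\deg F_1-\dots-\deg F_r}$.}\label{schmidt}

\medskip
We deduce a mean value estimate for the sequence $g$. For groups of class two a problem of this type is studied in \cite{IMMS}.

\St{Proposition} {\it There is $m=m(c)$ such that the equation
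\begin{equation}\label{word}
 g(k_1)^{-1}g(k_2)\,g(k_3)^{-1}g(k_4)\cdots g(k_{4m-1})^{-1}g(k_{4m})=1
\end{equation}
has $O(L^{4m-R})$ solutions in $I_L^{4m}$. The same is true with $g(k)^{-1}$ in place of $g(k)$.}\label{mean}

\medskip
\Proof The second equation is obtained from the first by a cyclic shift of the factors, so we consider (\ref{word}). Put $u_i=k_i-k_{i+1}$, where $k_{4m+1}=k_1$. After conjugation by $a^{k_1}$ the equation becomes
\begin{equation}\label{word2}
 b^{u_1}a^{u_2}\cdots b^{u_{4m-1}}a^{u_{4m}}=1 .
\end{equation}
Each $u$ comes from at most $L$ tuples $k$. So it is enough to show that (\ref{word2}) has $O(L^{4m-R-1})$ solutions in $[-L,L]^{4m}$.

In a solution the exponents of $a$ sum to zero, and so do the exponents of $b$. These two conditions define a subspace $\mathcal U$ with coordinates $u_1,\dots,u_{4m-2}$.

Let $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_c$ be the free nilpotent Lie algebra over $\mathbb Q$ with generators $X,Y$. By the Magnus--Witt theorem, $\dim\mathfrak g_j=r_j$. Send $a,b$ to $\exp X,\exp Y$. By the Campbell--Hausdorff formula, for $u\in\mathcal U$ the logarithm of the left side of (\ref{word2}) equals $\Phi_2(u)+\dots+\Phi_c(u)$, where $\Phi_j$ is a homogeneous polynomial map of degree $j$ with values in $\mathfrak g_j$. The coordinates of these maps are forms whose degrees sum to $R-1$. If Theorem \ref{schmidt} applies to them, it gives the required $O(L^{4m-2-(R-1)})$ solutions.

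To check the rank condition, take $m=2^{c+1}h_0$. Let $2\le j\le c$ and let $\xi\ne0$ be a linear functional on $\mathfrak g_j$. Some left--normed bracket $D$ of length $j$ in $X,Y$ has $\xi(D)\ne0$. Form the same group commutator from $a^t$ and $b^t$. It is a product of at most $2^{c+1}$ factors $a^{\pm t}$, $b^{\pm t}$, both of its exponent sums vanish, and its logarithm is $t^jD$ plus terms of higher degree.

Inserting zero exponents, we can write a product of $2h_0$ such commutators, with independent parameters $t_1,\dots,t_{2h_0}$, as the left side of (\ref{word2}). This is a linear substitution $u=u(t_1,\dots,t_{2h_0})\in\mathcal U$, and it turns $\xi(\Phi_j)$ into
\[
 \xi(D)\,(t_1^j+\dots+t_{2h_0}^j).
\]
If $\xi(\Phi_j)$ had rank less than $h_0$, the last form would be a sum of fewer than $h_0$ products of forms of positive degree. There are fewer factors than variables, so the factors would have a common complex zero $t\ne0$. The gradient of the form would vanish there. But it vanishes only at the origin. The proposition is proved.

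\Sec{Progressions.}

For a function $w:\Z\to\mathbb R$ supported on $I_L$, put $\Delta_kw(n)=w(n+k)w(n)$. Its Gowers norm of order $c+1$ is given by
\[
 \|w\|_U^{2^{c+1}}=L^{-c-2}\sum_{k_1,\dots,k_c}\Big|\sum_n\Delta_{k_1}\cdots\Delta_{k_c}w(n)\Big|^2 .
\]
This agrees with the usual normalization up to a bounded factor.

\St{Lemma} {\it For every unitary representation $\pi$ of $H$, the operator $\E_{n\in I_L}w(n)\pi(g(n))$ has norm $O(\|w\|_U)$.}\label{anti}

\medskip
\Proof For a sequence $v:\Z\to G$ put $\partial_kv(n)=v(n+k)v(n)^{-1}$. By the theorem of Lazard and Leibman (see \cite[Section 6]{GT}), the sequences whose derivatives of order $j$ lie in $G_j$ for every $j\ge1$ form a group under pointwise multiplication. This group contains $a^n$ and $b^{-n}$, and hence $g$. Since $G_{c+1}$ is trivial, $\partial_{k_1}\cdots\partial_{k_c}g(n)$ does not depend on $n$.

For $v:\Z\to H$ write $S(w,v)=L^{-1}\sum_nw(n)\pi(v(n))$. Then
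\[
 \|S(w,v)\|^2=\|S(w,v)S(w,v)^*\|\le 2\,\E_{|k|<L}\|S(\Delta_kw,\partial_kv)\| .
\]
We apply this $c$ times, starting from $v=g$, and use Jensen's inequality. The result is
\[
 \|S(w,g)\|^{2^c}\ll\E_{k_1,\dots,k_c}\Big|L^{-1}\sum_n\Delta_{k_1}\cdots\Delta_{k_c}w(n)\Big|\ll\|w\|_U^{2^c},
\]
which proves the lemma.

\medskip
Let $K\ge2$. A {\it $K$--nilsequence} is a sequence $F(x(n))$ of the following kind: $x(n)$ is a polynomial orbit on a filtered nilmanifold of degree $c$, dimension at most $K$ and complexity at most $e^K$, while $F$ is a complex function with $|F|\le1$ and Lipschitz constant at most $e^K$. See \cite{LSS1} for these notions. We need only the next two statements, which are \cite[Theorem 1.2]{LSS1} and \cite[Lemma 2.1]{LSS2}.

\St{Theorem} {\it Let $0<\eta\le1/10$. There is $K=(\log(1/\eta))^{O(1)}$ such that, whenever $|w|\le1$ and $\|w\|_U\ge\eta$, some $K$--nilsequence $\psi$ satisfies $|\E_{I_L}w\psi|\ge e^{-K}$.}\label{inv}

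\St{Theorem} {\it Given $J$ $K$--nilsequences, there are $\kappa_0\ge(JK)^{-O(1)}$ and a partition of $I_L$ into at most $2L^{1-\kappa_0}$ arithmetic progressions such that, on each progression, each of the sequences varies by at most $\exp(K^{O(1)})L^{-\kappa_0}$.}\label{part}

\St{Proposition} {\it Let $C_1$ be large enough, let $0<\eta\le1/10$, and suppose that
\begin{equation}\label{par}
 \kappa=\exp\big(-(\log(1/\eta))^{C_1}\big),\qquad \log L\ge\kappa^{-2},\qquad Q=\lfloor L^\kappa\rfloor .
\end{equation}
Consider at most $1/\eta$ functions $\rho:I_L\to[0,1]$, each satisfying $|\E_{I_L}w\rho|\ll\|w\|_U$ for all $w$. Then there is a family $\mathcal P$ of disjoint progressions in $I_L$ such that

$1)$ each $P\in\mathcal P$ has length $Q^2$ and difference at most $L/Q^3$;

$2)$ at most $4L/Q$ points of $I_L$ are not covered;

$3)$ $\E_{P\in\mathcal P}\,\E_{t\in P}\,|\rho(t)-\E_P\rho|\ll\eta$ for each of the functions $\rho$.}\label{flat}

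\medskip
\Proof We first approximate $\rho$ by nilsequences, using duality as in \cite{Go}. Take $K$ from Theorem \ref{inv}. Let $\mathcal N$ be the set of real parts of $K$--nilsequences, viewed as functions on $I_L$. Note that a $K$--nilsequence remains one after multiplication by a constant of modulus $1$. By the Hahn--Banach theorem, the distance in the norm $\E_{I_L}|\cdot|$ from $\rho$ to the convex hull of $e^K\mathcal N$ equals
\[
 \max_{|w|\le1}\Big(\E\, w\rho-e^K\sup_{\psi\in\mathcal N}\E\, w\psi\Big).
\]
If $\|w\|_U<\eta$, the expression in brackets is at most $O(\eta)$. If $\|w\|_U\ge\eta$, it is not positive, by Theorem \ref{inv}. So $\rho$ lies within $O(\eta)$ of a convex combination of functions from $e^K\mathcal N$.

Draw $J_0=\lceil e^{2K}\eta^{-2}\rceil$ independent samples from this combination. At each point their average has variance at most $\eta^2$. Hence some average $\rho'$ of $J_0$ functions from $e^K\mathcal N$ satisfies $\E|\rho-\rho'|\ll\eta$.

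Now apply Theorem \ref{part} once to all the nilsequences which occur. There are at most $J_0/\eta$ of them, so $\kappa_0\ge4\kappa$ if $C_1$ is large. We obtain at most $2L/Q^4$ progressions. On each of them every $\rho'$ varies by at most $\exp(K^{O(1)})Q^{-4}$. This is less than $\eta$, because $\log Q\ge1/\kappa-1$.

Discard the progressions of length at most $Q^3$. The others have difference at most $L/Q^3$. Cut them into pieces of length $Q^2$ and discard the remainders. This gives $1)$ and $2)$. The pieces cover at least half of $I_L$, so the average in $3)$ is at most $4\,\E|\rho-\rho'|+\eta\ll\eta$. The proof is complete.

\Sec{Energy.}

An {\it $M$--colouring} is a pair $(\tau_1,\tau_2)$ of maps from $G$ to sets of size at most $M$ such that
\[
 \tau_1(ax)=\tau_1(x),\qquad \tau_2(bx)=\tau_2(x)\qquad(x\in G).
\]
Let $A\subseteq B_L$ have density $\alpha$, and let $f$ be its indicator function. For $i=1,2$ let $\beta_i(t,j)$ be the density of $A$ in the set $\{x\in B_L:s(x)=t,\ \tau_i(x)=j\}$. We take it to be zero if this set is empty. Put $f_i(x)=\beta_i(s(x),\tau_i(x))$ for $x\in B_L$, and $f_i=0$ outside $B_L$. Thus on $B_L$ the function $f_i$ is the conditional expectation of $f$ given $(s,\tau_i)$.

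\medskip
\noindent{\it Definition.} The {\it energy} of $A$ with respect to the colouring is $\En=\E_{B_L}(f_1^2+f_2^2)$.

\medskip
Since $0\le f_i\le1$ and $f_i$ has mean $\alpha$, we have
\begin{equation}\label{en}
 2\alpha^2\le\En\le2\alpha .
\end{equation}
Also, for every real function $F$ of $(s,\tau_i)$,
\begin{equation}\label{var}
 \E_{B_L}f_i^2\ge\E_{B_L}(2fF-F^2),
\end{equation}
with equality for $F=f_i$. The following inequality is due to Q. Chu \cite{Ch}.

\St{Lemma} {\it Let $f_0$ be the conditional expectation of $f$ with respect to any partition of $B_L$. Then $\E_{B_L}f_0f_1f_2\ge\alpha^4$.}\label{chu}

\medskip
\Proof Each $f_i$ is positive on $A$, and summation over the cells of its partition gives $\sum_{x\in A}1/f_i(x)\le|B_L|$. By H\"older's inequality,
\[
 |A|^4\le\sum_{x\in A}f_0(x)f_1(x)f_2(x)\cdot\prod_{i=0}^2\sum_{x\in A}\frac1{f_i(x)}\le|B_L|^4\,\E_{B_L}f_0f_1f_2 .
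\]

We can now carry out one round of the plan. Below $m$ is the number from Proposition \ref{mean}.

\St{Theorem} {\it Let $C_2$ be large enough and $0<\eps\le1/2$. Suppose that $A\subseteq B_L$ has no corners, has density at least $\eps$, and has energy $\En$ with respect to an $M$--colouring. Put $\eta=\eps^4/(C_2M^2)$ and assume $(\ref{par})$. Then there are a set $A'\subseteq B_Q$ without corners and a $3M$--colouring with respect to which $A'$ has energy at least $\En+\eps^{64m}/C_2$.}\label{incr}

\medskip
\Proof Write $B=B_L$ and $\Omega=\Omega_L$. We have $\log Q\ge1/\eta-1\ge C_2\eps^{-4}-1$. So by the choice of $C_2$ we can make any error $O(1/Q)$ an arbitrarily small multiple of $\eps^{64m}$.

\medskip
{\it Step 1. The choice of progressions.} For colours $i,j$ and $t\in I_L$, let $\rho_{ij}(t)$ be the proportion of points $x\in a^t\Omega$ with $\tau_1(x)=i$ and $\tau_2(x)=j$. We have $\tau_1(a^th)=\tau_1(h)$ and $\tau_2(a^th)=\tau_2(g(t)h)$. Moreover $g(t)\Omega\subseteq\Omega_{C_3L}$ for all $t\in I_L$. Therefore
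\[
 \rho_{ij}(t)=|\Omega|^{-1}\sum_{h\in H}\xi_i(h)\,\zeta_j(g(t)h),
\]
where $\xi_i$ and $\zeta_j$ are the indicators of $\Omega\cap\tau_1^{-1}(i)$ and $\Omega_{C_3L}\cap\tau_2^{-1}(j)$. Both sets have size $O(|\Omega|)$. Lemma \ref{anti}, applied to the left regular representation, gives $|\E\,w\rho_{ij}|\ll\|w\|_U$. Let $\mathcal P$ be the family which Proposition \ref{flat} provides for these functions.

\medskip
{\it Step 2. The predicted number of corners.} For functions $F_0,F_1,F_2$ on $G$ put
\[
 \Lambda(F_0,F_1,F_2)=\E_{P\in\mathcal P}\,\E_{t',t\in P}\,\E_{x\in a^{t'}\Omega}\;F_0(x)\,F_1(a^{t-t'}x)\,F_2(b^{t-t'}x).
\]
As $A$ has no corners, only the terms with $t=t'$ contribute to $\Lambda(f,f,f)$. Hence $\Lambda(f,f,f)\le Q^{-2}$.

Let $\beta_0(P,i,j)$ be the density of $A$ among the points of $B$ with level in $P$ and colours $i,j$ (zero if there are none). These sets of points, together with the set of all remaining points, partition $B$. Let $f_0$ be the conditional expectation of $f$ for this partition.

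In the definition of $\Lambda$, the point $a^{t-t'}x$ lies in $B$, has level $t$ and has first colour $\tau_1(x)$. The point $b^{t-t'}x$ has level $t$ and second colour $\tau_2(x)$. Since $|t-t'|\le L/Q$, by (\ref{slice}) it lies in $B$ with probability $1-O(1/Q)$. Hence
\[
 \Lambda(f,f_1,f_2)=\E_{P}\,\E_{t\in P}\sum_{i,j}(\E_{t'\in P}\,\rho_{ij}(t'))\,\beta_0(P,i,j)\,\beta_1(t,i)\,\beta_2(t,j)+O(1/Q).
\]
By property $3)$ we may replace the average of $\rho_{ij}$ by $\rho_{ij}(t)$, with total error $O(M^2\eta)$. The main term then becomes the average of $f_0f_1f_2$ over the points of $B$ whose level is covered by $\mathcal P$. By property $2)$ and Lemma \ref{chu},
\[
 \Lambda(f,f_1,f_2)-\Lambda(f,f,f)\ge\eps^4-O(M^2\eta+1/Q)\ge\eps^4/2 .
\]
So one of two cases holds.

{\it Case 1:} $|\Lambda(f,f-f_1,f)|\ge\eps^4/4$. Put $\iota=1$, $(p,p')=(a,b)$, $F=f$.

{\it Case 2:} $|\Lambda(f,f_1,f-f_2)|\ge\eps^4/4$. Put $\iota=2$, $(p,p')=(b,a)$, $F=f_1$.

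We treat them together. Let $u=f-f_\iota$ and $\tilde g(k)=(p')^{-k}p^k$. Thus $\tilde g(k)$ is $g(k)$ in Case 1 and $g(k)^{-1}$ in Case 2. The functions $f,u,F$ are bounded by $1$ and vanish outside $B$.

\medskip
{\it Step 3. From the sparse graph to a box.} Fix $P=\{t_0+qk:k\in I_{Q^2}\}\in\mathcal P$. For $y,x\in G$ write $y\cdot x=\varphi_q(y)x$. This is an action of $G$, and $H$ preserves the set $Z=a^{t_0}H$. For functions on $Z$ define
\[
 \langle D,D'\rangle=|\Omega|^{-1}\sum_{z\in Z}D(z)D'(z),\qquad V_yD(z)=D(y\cdot z)\quad(y\in H).
\]
The operators $V_y$ are unitary and $V_yV_{y'}=V_{y'y}$. For a finite set $Y\subset H$ let $V_Y=\E_{y\in Y}V_y$. Below $k,l,l'$ run over $I_{Q^2}$.

The points of level $t_0+qk$ are exactly the points $p^k\cdot z$ with $z\in Z$. So the term corresponding to $P$ in the large value of $\Lambda$ found in Step 2 is
\[
 \Lambda_P=|\Omega|^{-1}\sum_{z\in Z}\E_{k,l}\;f(p^k\cdot z)\,u(p^l\cdot z)\,F\big((p')^l\tilde g(k)\cdot z\big),
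\]
and $\E_P|\Lambda_P|\ge\eps^4/4$. Put
\[
 D_{ll'}(z)=u(p^l\cdot z)\,u(p^{l'}\cdot z),\qquad
 \Psi_{ll'}(z)=F((p')^l\cdot z)\,F((p')^{l'}\cdot z),
\]
and $W=\E_kV_{\tilde g(k)}$. Every level of $B$ has $|\Omega|$ points, so $\|D_{ll'}\|\le1$ and $\|\Psi_{ll'}\|\le1$. The Cauchy--Schwarz inequality in the variables $z,k$ gives $\Lambda_P^2\le\E_{l,l'}\langle D_{ll'},W\Psi_{ll'}\rangle$. It follows that $\Lambda_P^4\le\E_{l,l'}\langle D_{ll'},WW^*D_{ll'}\rangle$. The operator $WW^*$ is positive, so the spectral theorem and Jensen's inequality yield
\begin{equation}\label{walk}
 \Lambda_P^{4m}\le\E_{l,l'}\langle D_{ll'},(WW^*)^mD_{ll'}\rangle=\sum_{y\in H}\nu(y)\,\omega(y).
\end{equation}
Here $\nu$ is the distribution of $\tilde g(k_1)^{-1}\tilde g(k_2)\cdots\tilde g(k_{2m-1})^{-1}\tilde g(k_{2m})$ for independent uniform $k_i\in I_{Q^2}$, and
\[
 \omega(y)=\E_{l,l'}\langle D_{ll'},V_yD_{ll'}\rangle
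 =|\Omega|^{-1}\sum_{z\in Z}\Big(\E_l\,u(p^l\cdot z)\,u(p^ly\cdot z)\Big)^2 .
\]
The two expressions show that $0\le\omega(y)\le1$.

Choose $C_4$ so that $\nu$ is supported on $\Omega^*=\Omega_{C_4Q^2}$ and $|p^l|\le C_4Q^2$ for all $l$. The sum $\sum_y\nu(y)^2$ is the probability that (\ref{word}) holds for $\tilde g$. By Proposition \ref{mean} it is $O(Q^{-2R})=O(1/|\Omega^*|)$. We apply the Cauchy--Schwarz inequality to (\ref{walk}) and use $\omega^2\le\omega$. This gives
\[
 \Lambda_P^{8m}\ll\E_{y\in\Omega^*}\,\omega(y)=\E_{l,l'}\langle D_{ll'},V_{\Omega^*}D_{ll'}\rangle,
\]
and therefore
\begin{equation}\label{big}
 \E_{l,l'}\|V_{\Omega^*}D_{ll'}\|^2\gg\Lambda_P^{16m}.
\end{equation}

\medskip
{\it Step 4. A random small box.} Choose $P\in\mathcal P$ uniformly, and then choose uniformly and independently
\[
 k_0\in\{0,Q,\dots,Q^2-Q\},\qquad l'\in I_{Q^2},\qquad z\in a^{t_0}\Omega .
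\]
Define $\theta:G\to G$ by $\theta(x)=xa^{k_0}\cdot z$, and let $A'=B_Q\cap\theta^{-1}(A)$. We have $\theta(a^nx)=a^{qn}\theta(x)$ and $\theta(b^nx)=b^{qn}\theta(x)$. So $A'$ has no corners.

For $x\in B_Q$ we have
\begin{equation}\label{short}
 |\varphi_q(xa^{k_0})|\ll qQ^2\le L/Q .
\end{equation}
If $x\in B_Q$ is also chosen uniformly, the level of $\theta(x)$ is uniform on the union of $\mathcal P$. By (\ref{slice}), (\ref{short}) and property $2)$, the distribution of $\theta(x)$ is then within $O(1/Q)$, in total variation, of the uniform distribution on $B$.

For $x\in G$ let $x^*$ be the point of level $t_0+ql'$ on the line $\{p^nx\}_{n\in\Z}$. Refine the colour $\tau_\iota(x)$ by recording which of the three sets $A$, $B\setminus A$, $G\setminus B$ contains $x^*$. Leave the other colour unchanged, and compose both colours with $\theta$. We obtain a $3M$--colouring $(\tau_1',\tau_2')$. Put $\psi(x)=u(x^*)$. Since $\tau_\iota(x^*)=\tau_\iota(x)$, the value $\psi(\theta(x))$ is determined by $\tau'_\iota(x)$.

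For $j\in I_Q$ consider the correlation of $u$ and $\psi$ on the $j$-th level of the small box:
\[
 \lambda_j=\E_{h\in\Omega_Q}\,(u\psi)(\theta(a^jh)).
\]
We claim that, on average over $j$ and all the random choices,
\begin{equation}\label{lam}
 \E\,\lambda_j^2\gg\eps^{64m}.
\end{equation}
Put $l=k_0+j$; it is uniform in $I_{Q^2}$. For $z'\in Z$ we have $(u\psi)(p^l\cdot z')=D_{ll'}(z')$. Also $a^jha^{k_0}=(a^jha^{-j})a^l$. Hence
\[
 \lambda_j=(V_{Yy_0}D_{ll'})(z),\qquad\mbox{where } Y=p^{-l}(a^j\Omega_Qa^{-j})p^l,\quad y_0=p^{-l}a^l\in H .
\]
The elements of $a^j\Omega_Qa^{-j}$ have size $O(Q)$. By Lemma \ref{fol}, $|y\Omega^*\triangle\Omega^*|\ll|\Omega^*|/Q$ for every $y\in Y$. Since $V_{\Omega^*}V_y=V_{y\Omega^*}$ and $V_{Yy_0}=V_{y_0}V_Y$, we get
\begin{equation}\label{down}
 \|V_{Yy_0}D_{ll'}\|=\|V_YD_{ll'}\|\ge\|V_{\Omega^*}V_YD_{ll'}\|\ge\|V_{\Omega^*}D_{ll'}\|-O(1/Q).
\end{equation}
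The norm on the left involves all $z\in Z$, while our random $z$ lies in $a^{t_0}\Omega$. But $|u\psi|\le1$ and $u$ vanishes outside $B$. So the other points contribute to the square of this norm at most
\[
 \E_{h\in\Omega_Q}\,|\Omega|^{-1}\,\big|\{z\in Z\setminus a^{t_0}\Omega:\ a^jha^{k_0}\cdot z\in B\}\big|\ll1/Q,
\]
by (\ref{slice}) and (\ref{short}). Together with (\ref{down}) this shows that
\[
 \E\,\lambda_j^2\ge\E_P\,\E_{l,l'}\|V_{\Omega^*}D_{ll'}\|^2-O(1/Q).
\]
Now (\ref{lam}) follows from (\ref{big}), because $\E_P\Lambda_P^{16m}\ge(\eps^4/4)^{16m}$.

\medskip
{\it Step 5. The increment.} Let $f_1',f_2'$ be the conditional expectations attached to $A'\subseteq B_Q$ and $(\tau_1',\tau_2')$. The function
\[
 F'(x)=\beta_\iota\big(s(\theta(x)),\tau_\iota(\theta(x))\big)+\lambda_{s(x)}\,\psi(\theta(x)),\qquad x\in B_Q,
\]
is bounded by $2$ and depends only on $s(x)$ and $\tau'_\iota(x)$. Suppose that $s(x)=j$ and $\theta(x)\in B$. Since $|\psi|\le1$, we then have
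\[
 2f(\theta(x))F'(x)-F'(x)^2\ \ge\ (2ff_\iota-f_\iota^2)(\theta(x))+2\lambda_j\,(u\psi)(\theta(x))-\lambda_j^2 .
\]
The event $\theta(x)\notin B$ has probability $O(1/Q)$. Over the $j$-th level of $B_Q$ the last two terms together have average $\lambda_j^2$. We apply (\ref{var}) to $A'$, average over all the random choices, and use the fact that $\theta(x)$ is almost uniform on $B$. This gives
\[
 \E\,\E_{B_Q}(f_\iota')^2\ge\E_Bf_\iota^2+\E\,\lambda_j^2-O(1/Q).
\]
For the other index $i\ne\iota$, the same argument without the term $\lambda_{s(x)}\psi(\theta(x))$ gives $\E\,\E_{B_Q}(f_i')^2\ge\E_Bf_i^2-O(1/Q)$. We add these inequalities and use (\ref{lam}). If $C_2$ is large, the expected energy of $A'$ is at least $\En+\eps^{64m}/C_2$. Some choice of $P,k_0,l',z$ attains this value, and the theorem is proved.

\Sec{Proof of the main results.}

We first consider the free group of class $c$.

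\St{Proposition} {\it Let $0<\delta\le1/2$ and $L\ge\exp\exp(\delta^{-C_5})$. Then every subset of $B_L$ of density at least $\delta$ contains a corner.}\label{free}

\medskip
\Proof Suppose that some such set has no corners. Give all lines the same colour. By (\ref{en}) the energy is at least $2\delta^2$. We apply Theorem \ref{incr} repeatedly with $\eps=\delta^2$. The energy only grows, so by (\ref{en}) every set which we obtain has density at least $\delta^2$.

Put $J=\lceil2C_2\delta^{-128m}\rceil$. We check that $J$ rounds can be performed. In each of them the number of colours is at most $3^J$. So $\log(1/\eta)\le\delta^{-O(1)}$, and hence $\kappa\ge\kappa_*$, where $\kappa_*=\exp(-\delta^{-C_6})$. A round replaces the current size $L'$ of the box by $\lfloor (L')^\kappa\rfloor\ge(L')^{\kappa_*/2}$. Thus (\ref{par}) holds throughout, provided that
\[
 (\kappa_*/2)^J\log L\ge\kappa_*^{-2}.
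\]
This follows from $\log\log L\ge\delta^{-C_5}$ if $C_5$ is large. After $J$ rounds the energy exceeds $2$, which contradicts (\ref{en}). The proposition follows.

\medskip
To make the side positive we use a set together with its reflection. This is a version of a well--known device of B. Green for $\Z^2$. Given a group of class at most $c$ with two distinguished generators, let $\pi_+$ be the homomorphism from $G$ taking $a,b$ to these generators. Let $\pi_-$ be the homomorphism taking $a,b$ to their inverses.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} We have $|G(N)|\asymp N^{R+1}$. Taking a maximal family of disjoint balls of radius $\lfloor N/2\rfloor$ with centres in $G(2N)$, we see that $G(2N)$ is covered by $O(1)$ translates of $G(N)$. The same is then true in $\Gamma$. So $|\Gamma(2N)|\le C_7|\Gamma(N)|$.

Put $\delta_1=(\delta/C_7)^2$ and $L=\lceil\exp\exp(\delta_1^{-C_5})\rceil$. If $C$ is large, then $B_L\subseteq G(N)$. Choose $z_+,z_-\in\Gamma(2N)$ uniformly and independently, and let
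\[
 A_1=\{y\in B_L:\ \pi_+(y)z_+\in A,\ \ \pi_-(y)z_-\in A\}.
\]
Each $y\in B_L$ lies in $A_1$ with probability $(|A|/|\Gamma(2N)|)^2\ge\delta_1$. Fix $z_\pm$ for which $A_1$ has density at least $\delta_1$. By Proposition \ref{free}, $A_1$ contains a corner of some side $n\ne0$. Its two images are corners in $A$ with sides $n$ and $-n$, and one of these is positive.

\medskip
\noindent{\bf Proof of Theorem \ref{dyn}.} Define $\pi_\pm$ by the generators $T,S$. Put $\delta_1=\delta^2/2$ and $L=\lceil\exp\exp(\delta_1^{-C_5})\rceil$. For $(x_+,x_-)\in X\times X$ consider the set
\[
 \{y\in B_L:\ \pi_+(y)x_+\in E,\ \ \pi_-(y)x_-\in E\}.
\]
Its expected density is at least $2\delta_1$. So with probability at least $\delta_1$ its density is at least $\delta_1$, and then it contains a corner. There are at most $2L|B_L|$ corners in $B_L$, and their sides satisfy $0<|n|<L$. Hence one fixed corner $y,a^ny,b^ny$ lies in our set with probability at least $\delta_1/(2L|B_L|)$.

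On this event the point $\pi_+(y)x_+$ (if $n>0$) or $\pi_-(y)x_-$ (if $n<0$) belongs to $E\cap T^{-|n|}E\cap S^{-|n|}E$. The maps $\pi_\pm(y)$ preserve $\mu$, so this intersection has measure at least $\delta_1/(2L|B_L|)\gg\delta^2L^{-R-2}$. For large $C$ we have $|n|\le N$, and the measure is at least $1/N$. Theorem \ref{dyn} is proved.

\begin{thebibliography}{99}

\bibitem{AS} M. Ajtai, E. Szemer\'edi, Sets of lattice points that form no squares, Studia Sci. Math. Hungar. 9 (1974).

\bibitem{Ba} H. Bass, The degree of polynomial growth of finitely generated nilpotent groups, Proc. London Math. Soc. 25 (1972).

\bibitem{BL1} V. Bergelson, A. Leibman, A nilpotent Roth theorem, Invent. Math. 147 (2002).

\bibitem{BL2} V. Bergelson, A. Leibman, Failure of the Roth theorem for solvable groups of exponential growth, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem{Be} A. Berger, Popular differences for corners in abelian groups, arXiv:1909.12350.

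\bibitem{Ch} Q. Chu, Multiple recurrence for two commuting transformations, Ergodic Theory Dynam. Systems 31 (2011).

\bibitem{FK} H. Furstenberg, Y. Katznelson, An ergodic Szemer\'edi theorem for commuting transformations, J. Analyse Math. 34 (1978).

\bibitem{Go} W.T. Gowers, Decompositions, approximate structure, transference, and the Hahn--Banach theorem, Bull. London Math. Soc. 42 (2010).

\bibitem{GT} B. Green, T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, Ann. of Math. 175 (2012).

\bibitem{Gu} Y. Guivarc'h, Croissance polynomiale et p\'eriodes des fonctions harmoniques, Bull. Soc. Math. France 101 (1973).

\bibitem{Ha} P. Hall, The Edmonton notes on nilpotent groups, Queen Mary College, London, 1969.

\bibitem{IMMS} A.D. Ionescu, \'A. Magyar, M. Mirek, T.Z. Szarek, Polynomial averages and pointwise ergodic theorems on nilpotent groups, Invent. Math. 231 (2023).

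\bibitem{JLLOS} M. Jaber, Y.P. Liu, S. Lovett, A. Ostuni, M. Sawhney, Quasipolynomial bounds for the corners theorem, arXiv:2504.07006.

\bibitem{KKL} N. Kravitz, B. Kuca, J. Leng, Corners with polynomial side length, preprint, 2024.

\bibitem{Le} A. Leibman, Multiple recurrence theorem for measure preserving actions of a nilpotent group, Geom. Funct. Anal. 8 (1998).

\bibitem{LSS1} J. Leng, A. Sah, M. Sawhney, Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm, arXiv:2402.17994.

\bibitem{LSS2} J. Leng, A. Sah, M. Sawhney, Improved bounds for Szemer\'edi's theorem, arXiv:2402.17995.

\bibitem{Ma} M. Mandache, A variant of the corners theorem, arXiv:1804.03972.

\bibitem{Sc} W.M. Schmidt, The density of integer points on homogeneous varieties, Acta Math. 154 (1985).

\bibitem{Sh1} I.D. Shkredov, On one problem of Gowers, arXiv preprint, 2004.

\bibitem{Sh2} I.D. Shkredov, On a generalization of Szemer\'edi's theorem, Proc. London Math. Soc. 93 (2006).

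\end{thebibliography}

\end{document}
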